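# Vanishing Cycles and the Topological Type of a Hypersurface

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Durfee and Kato, the Seifert form determines the topological type of an isolated hypersurface singularity in at least four variables. We extend this theorem to critical loci of any dimension $s$. The Seifert form is replaced by the sheaf of vanishing cycles with coefficients in the sphere spectrum, together with a cup product. In $N\ge 3s+4$ variables, this is a complete invariant of the embedded germ up to oriented subanalytic homeomorphism. Every germ satisfies the inequality after $2s+3$ squares are added. We deduce that, in the same range, the ordinary perverse sheaf of vanishing cycles and its monodromy leave only finitely many possibilities for the embedded topological type.

## §0. Introduction

Let $\mathcal U$ be a small open ball about the origin in $\mathbb C^N$, and let $f:(\mathcal U,\mathbf 0)\to(\mathbb C,0)$ be a non-constant analytic function with a critical point at $\mathbf 0$. Let $V=V(f)$ be its zero set, let $\Sigma=\Sigma f\subseteq V$ be its critical locus, and let $s=\dim_{\mathbf 0}\Sigma$. We regard
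$$\mathbf P_f:=\phi_f[-1]\,\mathbb Z^\bullet_{\mathcal U}[N]$$
as a perverse sheaf on $\Sigma$, and we denote its monodromy by $T$.

An *equivalence* between reduced germs $f$ and $g$ is a germ of a homeomorphism of $(\mathbb C^N,\mathbf 0)$ which takes $V(f)$ onto $V(g)$ and preserves the orientations of $\mathbb C^N$ and of the hypersurfaces.

In [**M1**], Massey calculates the normal data of vanishing cycles, shows that they govern Thom's $a_f$ condition, and argues that they are the right object to study. We ask how much they remember: do the vanishing cycles determine $f$ up to equivalence?

When $s=0$ and $N\geq4$, the answer is classical. Durfee [**D**] and Kato [**K**], building on work of Levine [**Le**], proved that the Milnor lattice with its Seifert form is a complete invariant. When $s>0$, the general results known to us concern families. Constant Lê numbers give constant Milnor fibrations when the critical locus has large enough codimension [**M4**]. Fernández de Bobadilla proved that they give constant topological type when $s=1$ [**B2**], and that they need not do so when $s=3$ [**B1**]. These results do not compare two germs which are not joined by a family.

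In Section 1, we define the *Seifert sheaf* of $f$. It consists of the vanishing cycles with coefficients in the sphere spectrum and a perfect pairing on them. Our main result, Theorem 3.2, is the following.

*If $N\ge3s+4$, then a subanalytic homeomorphism $\Sigma f\to\Sigma g$ extends to a subanalytic equivalence between $f$ and $g$ if and only if the Seifert sheaves are isometric over it.*

Nothing is assumed about the singularities of $\Sigma$ or about the transversal singularities of $f$. Adding a square to $f$ only shifts the Seifert sheaf, so the theorem classifies all germs up to the addition of squares.

The proof is modelled on Farber's classification of stable knots by homotopy Seifert pairings ([**F1**], [**F2**]), which rests on Wall's embedding theorem [**W1**]. Farber's theorem does not apply here, since the link of $V$ is singular. We cut a neighborhood of $\Sigma$ into dual cones, as in [**C**]. This gives a system of manifolds indexed by the simplices of $\Sigma$, and a constructible sheaf is a diagram indexed by the same simplices. Section 2 proves a uniqueness theorem for submanifolds of such a system. We apply it first to $\{\operatorname{Re}f\le0\}$, and then to the Milnor fibres inside $\{\operatorname{Re}f=0\}$.

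In Section 4, we return to integer coefficients. Theorem 4.3 says that, for $N\ge3s+4$, *the pair $(\mathbf P_f,T)$ determines $f$ up to finitely many equivalence classes.* Farber obtained finiteness results of this kind for stable knots in [**F2**]. When $s\le1$, we also remove the word "subanalytic" from the main theorem.

## §1. The Seifert Sheaf

We write $\mathbb S$ for the sphere spectrum, and we use the six operations on sheaves of spectra [**V**]. Such a sheaf is *constructible* if its stalks are finite spectra and it is locally constant on the open simplices of some subanalytic triangulation. Taking sections over open stars identifies the sheaves which are constructible for a given triangulation with the diagrams of finite spectra indexed by its simplices ([**L1**], A.9.3).

On constructible sheaves, the functor $-\otimes\mathbb Z$ takes values in the usual constructible derived category, commutes with the operations that we use, and detects equivalences. In particular, biduality follows from biduality over $\mathbb Z$ [**K-S**]. An equation between morphisms will mean that they are homotopic.

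For a closed set $A\subseteq\mathcal U$, let $\Gamma_A$ be the fibre of $\mathbb S_{\mathcal U}\to j_*\mathbb S$, where $j$ is the inclusion of $\mathcal U-A$. The maps to $\mathbb S_{\mathcal U}$ multiply to give a product $\Gamma_A\otimes\Gamma_B\to\mathbb S_{\mathcal U}$.

A *sector* is a set $S=\{re^{it}\mid r\ge0,\ a\le t\le b\}$ with $0\le b-a<2\pi$. Put $\Phi_S:=(\Gamma_{f^{-1}(S)})|_V$. By the fibration theorem [**Mi**], the complement of $f^{-1}(S)$ in a small ball about $\mathbf x\in V$ has the homotopy type of the Milnor fibre at $\mathbf x$. Thus $\Phi_S$ is supported on $\Sigma$, inclusions of sectors induce equivalences, and $\Phi_S\otimes\mathbb Z\cong\mathbf P_f[-N]$. We take $T$ to be the automorphism obtained by carrying a sector once counterclockwise about the origin.

Set
$$Z_\pm:=\{\pm\operatorname{Re}f\ge0\},\qquad Y:=Z_+\cap Z_-,\qquad Y_\pm:=Y\cap\{\pm\operatorname{Im}f\ge0\},$$
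$$\Phi_\pm:=(\Gamma_{Z_\pm})|_\Sigma,\qquad \Phi_f:=(\Gamma_{Y_-})|_\Sigma .$$
The inclusions $Y_-\subseteq Z_\pm$ give equivalences $\rho_\pm:\Phi_f\to\Phi_\pm$.

Since $Y-\Sigma$ is a smooth hypersurface, the sheaves $\Gamma_{Z_\pm}$ have zero stalks there. Hence $\Gamma_{Z_+}\otimes\Gamma_{Z_-}$ is supported on $\Sigma$. If $i:\Sigma\to\mathcal U$ is the inclusion, the product is therefore adjoint to a map
$$\beta:\Phi_+\otimes\Phi_-\longrightarrow i^!\,\mathbb S_{\mathcal U}\cong\omega_\Sigma[-2N].$$
Here $\omega_\Sigma$ is the dualizing sheaf. As $\mathcal U$ is contractible, its orientation determines the last equivalence up to homotopy. Thus $\beta$ depends only on that orientation and on the sets $Z_\pm$ and $\Sigma$.

**Definition 1.1.** The *Seifert sheaf* of $f$ is the germ at $\mathbf 0$ of the pair $(\Phi_f,\theta_f)$, where
$$\theta_f:=\beta\circ(\rho_+\otimes\rho_-):\Phi_f\otimes\Phi_f\to\omega_\Sigma[-2N].$$
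An *isometry over* a germ of a homeomorphism $k:(\Sigma f,\mathbf 0)\to(\Sigma g,\mathbf 0)$ is an equivalence $\alpha:k^*\Phi_g\to\Phi_f$ such that $\theta_f\circ(\alpha\otimes\alpha)=k^*\theta_g$. Tensoring with $\mathbb Z$ gives the *integral Seifert sheaf*.

Part a) below is the familiar self-duality of vanishing cycles; compare [**M3**].

**Lemma 1.2.**

a) *The pairings $\beta$ and $\theta_f$ are perfect.*

b) *If $\tau$ interchanges the two factors of $\Phi_f\otimes\Phi_f$, then $\theta_f\circ\tau=\theta_f\circ(T^{-1}\otimes1)$.*

*Proof.* a) Let $j$ be the inclusion of $\{\operatorname{Re}f<0\}$, and let $D':=\mathcal Hom(-,\mathbb S_{\mathcal U})$. Dualize the triangle $j_!\mathbb S\to\Gamma_{Z_-}\to i_*\Phi_-$. By biduality, we obtain the lower row of
$$\begin{array}{ccccc}\Gamma_{Z_+}&\to&\mathbb S_{\mathcal U}&\to&j_*\mathbb S\\ \downarrow&&\downarrow&&\|\\ D'(i_*\Phi_-)&\to&\mathbb S_{Z_-}&\to&j_*\mathbb S .\end{array}$$
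The middle arrow is restriction, which is dual to $\Gamma_{Z_-}\to\mathbb S_{\mathcal U}$. There is only one compatible left arrow, because $j^*\Gamma_{Z_+}=0$; hence it is the adjoint of $\beta$. The middle arrow is an equivalence along $\Sigma$, and so the left one is also.

b) For any two sectors which meet only at $0$, the product gives a pairing $\Phi_S\otimes\Phi_{S'}\to\omega_\Sigma[-2N]$. These pairings commute with inclusions of sectors and with interchanging the factors.

Transport $\Phi_f$ from the ray at angle $-\pi/2$ to the rays at angles $a$ and $b$, and call the resulting pairing $\theta_{a,b}$. It is independent of $(a,b)$ as long as $0<a-b<2\pi$, and $\theta_f=\theta_{0,-\pi}$. Therefore
$$\theta_f\circ\tau=\theta_{-\pi,0}=\theta_{\pi,0}\circ(T^{-1}\otimes1)=\theta_f\circ(T^{-1}\otimes 1).\qquad\square$$

**Proposition 1.3.** *An equivalence $h$ between reduced germs $f$ and $g$ takes $\Sigma f$ onto $\Sigma g$, and the Seifert sheaves are isometric over $h|_{\Sigma f}$.*

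*Proof.* We shall recover the Seifert sheaf from the homotopy class of $a:=f/|f|:\mathcal U-V\to S^1$.

Let $j$ be the inclusion of $\mathcal U-V$, let $e:\mathbb R\to S^1$ be the universal covering, and let $\mathcal M$ be the fibre of $\mathbb S_{\mathcal U}\to j_*a^*e_*\mathbb S$. A section of $e$ over $S^1-\{-i\}$ gives a map $\mathcal M\to\Gamma_{Y_-}$. By the fibration theorem, it is an equivalence along $V$.

The product $\mathcal M\otimes\mathcal M\to\mathbb S_{\mathcal U}$ factors through $\Gamma_{Z_+}\otimes\Gamma_{Z_-}$, which vanishes off $V$. This provides a null-homotopy of the product over $\mathcal U-V$, and thus a lift $\mathcal M\otimes\mathcal M\to\Gamma_V$. Along $V$, this lift is adjoint to $\theta_f$.

Since $a$ is a submersion, the null-homotopy is the pull-back by $a$ of a fixed null-homotopy of a map between locally constant sheaves on $S^1$. Consequently, $\mathcal M$ and the lift can be defined for any continuous $a$, and homotopic maps give isomorphic results.

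The class of $a$ in $H^1(\mathcal U-V;\mathbb Z)$ is Alexander dual to the fundamental cycle of $V$, so $h$ preserves it. Finally, $\Sigma$ is the support of $\mathcal M|_V$, by A'Campo's theorem [**A**]. $\square$

**Proposition 1.4.** *Let $z$ be a new variable. The Seifert sheaves of $f+z^2$ and $g+z^2$ are isometric over $k$ if and only if those of $f$ and $g$ are.*

*Proof.* Put $q=z^2$. A convex sector $S$ is closed under addition, so $f^{-1}(S)\times q^{-1}(S)\subseteq(f+q)^{-1}(S)$. The external product thus gives a map
$$\Phi_S(f)\boxtimes\Phi_S(q)\to\Phi_S(f+q).$$
These maps commute with inclusions of convex sectors and with products. They are equivalences for half-planes, by 1.2 and 1.4 of [**M2**], and hence for rays.

Thus the Seifert sheaf of $f+q$ is the tensor product of those of $f$ and $q$. The Seifert sheaf of $q$ is $\mathbb S[-1]$ with a perfect pairing, and tensoring with it is invertible. $\square$

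## §2. Blocked Manifolds

This section is purely topological. Fix a finite simplicial complex and a vertex of it. Let $\mathcal K$ be the partially ordered set of simplices which contain that vertex.

**Definition 2.1.** A *blocked space* is a compact polyhedron $A$ which is the union of subpolyhedra $A_\sigma$, $\sigma\in\mathcal K$, called its *blocks*. We require that $A_\sigma\cap A_\tau=A_\rho$ if $\sigma$ and $\tau$ span a simplex $\rho$, and that the intersection be empty otherwise. Put
$$\partial_0A_\sigma:=\bigcup_{\tau>\sigma}A_\tau .$$
We write $\operatorname{hdim}A\le d$ if every $A_\sigma$ is obtained, up to homotopy, by attaching cells of dimension at most $d$ to $\partial_0A_\sigma$.

Maps and homotopies of blocked spaces are required to preserve blocks, and connectivity statements refer to every block.

A blocked space is a cofibrant diagram. Thus the set $[A,B]$ of homotopy classes is the set of morphisms in the homotopy category of diagrams, and a map which is an equivalence on each block has a homotopy inverse. Obstruction theory, applied one block at a time, gives:

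$(\dagger)$ *If $\operatorname{hdim}A\le d$ and $B\to B'$ is a $(d+1)$-connected map of diagrams, then $[A,B]\to[A,B']$ is bijective.*

For a diagram of spaces $A$, let $\Lambda A$ be the diagram of spectra whose value at $\sigma$ is the fibre of $\mathbb S\to\mathbb S^{A_\sigma}$.

**Lemma 2.2.** *Let $A$ and $B$ be $r$-connected blocked spaces. Suppose that $\operatorname{hdim}A\le2r$ and that $\dim\sigma\le r-1$ for all $\sigma\in\mathcal K$. Then $\Lambda:[A,B]\to[\Lambda B,\Lambda A]$ is bijective.*

*Proof.* The nerve of $\mathcal K$ has dimension at most $r-1$, so the homotopy limits of $A$ and $B$ are non-empty and simply connected. We may therefore treat $A$ and $B$ as pointed diagrams, and free and pointed homotopy classes agree.

Now $\Lambda A$ is a shift of the Spanier–Whitehead dual of the suspension spectrum of $A$. The map in question is thus induced by $B\to\Omega^\infty\Sigma^\infty B$, which is $(2r+1)$-connected by Freudenthal's theorem. Relative to its base point, $A$ still has cells of dimension at most $2r$. The pointed form of $(\dagger)$ finishes the proof. $\square$

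The next lemma is the relative form of Wall's embedding theorem ([**W1**], [**Ho**]). We recall how it follows from this theorem of Hudson [**H**]: if $R$ is a PL $m$-manifold, $j\le m-3$, and $(R,\partial R)$ is $(2j-m+1)$-connected, then every map $(D^j,S^{j-1})\to(R,\partial R)$ is homotopic, as a map of pairs, to a proper embedding.

**Lemma 2.3.** *Let $X$ be a compact PL $m$-manifold, and let $J\subseteq\partial X$ be a compact submanifold of codimension zero. Let $K$ be obtained from $J$ by attaching finitely many cells of dimension at most $d\le m-3$. Let $u:K\to X$ be a $(2d-m+1)$-connected map which extends the inclusion of $J$.*

*Then $u$ is homotopic, relative to $J$, to a homotopy equivalence from $K$ to a codimension zero submanifold $G\subseteq X$. Moreover, $G\cap\partial X=J$, and $G$ is obtained from a collar on $J$ by attaching handles of index at most $d$.*

*Proof.* Begin with a collar on $J$, and treat the cells in order of non-decreasing dimension. Suppose that the subcomplex $K_0$ has been mapped by an equivalence to $G_0$, and that the next cell has dimension $j$. Let $R$ be the closure of $X-G_0$, and let $\Delta:=R\cap G_0$.

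The dual handles show that $(G_0,\Delta)$ is $(m-j-1)$-connected. If $2j<m$, we can therefore push the cell into $(R,\Delta)$ and embed it by general position.

Suppose that $2j\ge m$. Since $K_0\to K$ is $(j-1)$-connected, the pair $(X,G_0)$ is $(2j-m+1)$-connected. Since $m-j-1\ge2$, the inclusions $\Delta\to G_0$ and $R\to X$ are isomorphisms on $\pi_0$ and $\pi_1$. Excision in universal covers and the Hurewicz theorem then show that $(R,\Delta)$ is $(2j-m+1)$-connected. By homotopy excision, $\pi_j(R,\Delta)\to\pi_j(X,G_0)$ is onto. Hudson's theorem, applied after deleting the rest of $\partial R$, represents the cell by an embedded disk.

In either case, a regular neighborhood of the disk is a $j$-handle, because the codimension is at least three. Add this handle to $G_0$. $\square$

**Definition 2.4.** A *blocked $n$-manifold* is a blocked space $Q$ such that each $Q_\sigma$ is a PL manifold of dimension $n_\sigma:=n-\dim\sigma$ with boundary $\partial_0Q_\sigma$.

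A *splitting* $(A,B,C)$ of $Q$ is a decomposition into subpolyhedra $Q=A\cup B$, with $C=A\cap B$, subject to the following conditions. When blocks are defined by intersecting with the $Q_\sigma$, the space $C$ is a blocked $(n-1)$-manifold, and $A_\sigma$ and $B_\sigma$ are $n_\sigma$-manifolds with boundaries $\partial_0A_\sigma\cup C_\sigma$ and $\partial_0B_\sigma\cup C_\sigma$.

Suppose that $(A,C)$ is $(q-1)$-connected and that $3\le q\le n_\sigma-3$. By elimination of handles [**W2**], $A_\sigma$ is built on $C_\sigma$ with handles of index at least $q$. Dually:

$(\ddagger)$ *$A_\sigma$ is built on $\partial_0A_\sigma$ with handles of index at most $n_\sigma-q$.*

**Proposition 2.5.** *Let $(A,B,C)$ and $(A',B',C')$ be splittings of a blocked $n$-manifold $Q$, and suppose that all seven spaces are simply connected. Let $q$ satisfy $3\le q\le n_\sigma-3$ for all $\sigma$. Assume that $(A,C)$ is $(q-1)$-connected and that $(Q,A)$ is $(n-2q+2)$-connected.*

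*Let $\varphi:A\to A'$ be a homotopy equivalence which, as a map into $Q$, is homotopic to the inclusion. Then there is a block-preserving PL homeomorphism $H$ of $Q\times I$ which is the identity on $Q\times0$ and restricts on $Q\times1$ to a homeomorphism $h$ of $Q$ with*
$$h(A)=A',\qquad h(B)=B',\qquad h|_A\simeq\varphi .$$

*Proof.* Let $\mathrm{Cyl}$ be the mapping cylinder of $\varphi$. The given homotopy defines a map $u:\mathrm{Cyl}\to Q\times I$ which includes the two ends as $A\times0$ and $A'\times1$. By descending induction on $\sigma$, we construct $H$ on $Q_\sigma\times I$ and deform $u$, keeping the ends fixed, so that $u(\mathrm{Cyl}_\sigma)\subseteq H(A_\sigma\times I)$.

Suppose that this has been done for all $\tau>\sigma$. Then
$$J:=(A_\sigma\times0)\ \cup\ H(\partial_0A_\sigma\times I)\ \cup\ (A'_\sigma\times1)$$
is a codimension zero submanifold of $\partial(Q_\sigma\times I)$, and $u$ maps $A_\sigma\cup\partial_0\mathrm{Cyl}_\sigma\cup A'_\sigma$ to $J$ by an equivalence. Use this map to attach $\mathrm{Cyl}_\sigma$ to $J$, and call the result $K$.

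The pair $(K,J)$ has the homotopy type of $(A_\sigma,\partial_0A_\sigma)\times(I,\partial I)$. By $(\ddagger)$, we may take its cells to have dimension at most $d:=n_\sigma-q+1$. With $m:=n_\sigma+1$, we have
$$d\le m-3,\qquad 2d-m+1=n_\sigma-2q+2\le n-2q+2 .$$
As $K\simeq A_\sigma$, Lemma 2.3 applies to $K\to Q_\sigma\times I$. Let $G$ be the resulting submanifold, and extend the deformation of $u$ over the remaining blocks. Both $A_\sigma\times0$ and $A'_\sigma\times1$ include into $G$ by equivalences.

Let $G^c$ be the closure of the complement of $G$, and let $\Delta:=G\cap G^c$. We claim that $\Delta$, $G$ and $G^c$ are simply connected $h$-cobordisms. This is already known for $G$.

The dual handles of $G$ have index at least $q\ge3$, so $\Delta$ is simply connected. By Poincaré duality,
$$H_*(G,\ A_\sigma\cup\Delta)\cong H^{m-*}\big(G,\ H(\partial_0A_\sigma\times I)\cup A'_\sigma\big)\cong H^{m-*}(G,A'_\sigma)=0 .$$
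Since $H_*(G,A_\sigma)=0$, it follows that $H_*(\Delta,C_\sigma)=0$. Van Kampen's theorem shows that $G^c$ is simply connected. Comparing the Mayer–Vietoris sequences of $A_\sigma\cup B_\sigma$ and $G\cup G^c$ gives $H_*(G^c,B_\sigma)=0$. The same arguments apply at the other end, and the claim follows.

We have $\dim\Delta=n_\sigma\ge6$. The relative $h$-cobordism theorem ([**R-S**], Chapter 6) extends the product structure given over $\partial Q_\sigma$, first to $\Delta$ and then to $G$ and $G^c$. This defines $H$ on $Q_\sigma\times I$, with $H(A_\sigma\times I)=G$, and completes the induction.

Inside $H(A\times I)$, the inclusion of $A\times0$ is homotopic to $\varphi$ by means of $u$, and to $h|_A$ by means of $H$. The inclusion of $A'\times1$ in $H(A\times I)$ is an equivalence, so $h|_A\simeq\varphi$. $\square$

## §3. The Main Theorem

Put $c:=N-s$. In this section we assume that $N\ge3s+4$, that is,
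$$c\ge2s+4 .$$

Choose a subanalytic triangulation near $\mathbf 0$ in which $\mathbf 0$ is a vertex, the sets $Z_\pm$ and $Y_\pm$ are subcomplexes, and $\Sigma$ is a full subcomplex. By the uniqueness of subanalytic triangulations [**S-Y**], the ambient space is a PL manifold. So are $Z_\pm$, $Y$, $Y_\pm$ and $V$ away from $\Sigma$, with their evident boundaries.

Let $\mathcal K$ be the set of simplices of $\Sigma$ which contain $\mathbf 0$. They have dimension at most $2s$. For a subcomplex $A\supseteq\Sigma$ and $\sigma\in\mathcal K$, let $A_\sigma$ be the part of the barycentric subdivision spanned by the barycenters $\hat\tau$ with $\sigma<\tau\subseteq A$ and $\tau\not\subseteq\Sigma$. In this way,
$$\mathcal U,\ Z_\pm,\ Y,\ Y_\pm,\ V\qquad\text{yield blocked spaces}\qquad E,\ W_\pm,\ M,\ F_\pm,\ L .$$

The block $A_\sigma$ is the link of $\sigma$ in $A$, less the open derived neighborhood of the link of $\sigma$ in $\Sigma$. The frontier of this neighborhood is $\partial_0A_\sigma$, and it is bicollared. Hence $E$ is a blocked $(2N-1)$-manifold with splitting $(W_-,W_+,M)$, and $M$ is a blocked $(2N-2)$-manifold with splitting $(F_+,F_-,L)$.

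### Coning

Let $O$ be the open star of $\mathbf 0$ in the barycentric subdivision. A point of $O-\Sigma$ is uniquely a convex combination, with positive coefficients,
$$\mathbf x=t_0\hat\sigma_0+\dots+t_j\hat\sigma_j+t\,\mathbf e,\qquad \{\mathbf 0\}=\sigma_0<\dots<\sigma_j\ \text{ in }\mathcal K,\quad \mathbf e\in E_{\sigma_j}.$$
The points of $O\cap\Sigma$ are those with $t=0$. A block-preserving PL homeomorphism $h$ of $E$ has a *cone*, obtained by replacing $\mathbf e$ with $h(\mathbf e)$. The cone is a PL homeomorphism of $O$ which is the identity on $\Sigma$.

Let $O_\sigma\subseteq O$ be the set on which $\sigma_j\ge\sigma$. It is open and contractible, and it meets $\Sigma$ in the same set as $O\cap\operatorname{star}(\sigma)$. The projection $\mathbf x\mapsto\mathbf e$ is a homotopy equivalence $O_\sigma-\Sigma\to E_\sigma$ which respects every subcomplex containing $\Sigma$. To see this, shrink to zero the coefficients $t_l$ with $l>0$ and $\sigma_l\not\ge\sigma$, and then move linearly to $\frac13(\hat\sigma_0+\hat\sigma+\mathbf e)$.

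The same projection is an equivalence on $\operatorname{star}(\sigma)-\Sigma$. So the diagram which corresponds to the sheaf $(\Gamma_A)|_\Sigma$ is $\Lambda(E-A)$. In particular,
$$\Phi_+=\Lambda W_-,\qquad\Phi_-=\Lambda W_+,\qquad\Phi_f=\Lambda(E-F_-).$$
Cones preserve the sets $O_\sigma$ and commute with the projection. Hence these identifications are natural with respect to cones.

**Lemma 3.1.**

a) *$E$ is $(2c-2)$-connected. The spaces $W_\pm$ and $F_\pm$ are $(c-2)$-connected, and each of $F_+$, $F_-$ includes into each of $W_+$, $W_-$ by an equivalence.*

b) *$L$ and $M$ are simply connected.*

c) *The pairs $(W_\pm,M)$ are $(c-1)$-connected. The pairs $(M,F_\pm)$ and $(F_\pm,L)$ are $(c-2)$-connected.*

d) *The map $M\to W_+\times W_-$ is $(2c-3)$-connected.*

e) *$W_\pm$ and $F_\pm$ have $\operatorname{hdim}\le2c-5$.*

f) *Let $\iota_\pm:F_+\to W_\pm$ be the inclusions. Then $\rho_-\rho_+^{-1}=\Lambda(\iota_-\iota_+^{-1})$.*

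*Proof.* a) The block $E_\sigma$ has the homotopy type of the complement of a subcomplex of codimension at least $2c$ in a sphere. This gives the first assertion.

After its boundary is deleted, each of $Z_\pm-\Sigma$ and $Y_\pm-\Sigma$ is the inverse image under $f/|f|$ of an arc or a point. By the fibration theorem, the corresponding blocks all have the homotopy type of the Milnor fibre at an interior point of $\sigma$, and the inclusions are equivalences. This fibre is $(c-2)$-connected by the theorem of Kato and Matsumoto [**K-M**].

b) Choose a Whitney stratification of $V$ in which $\Sigma$ is a union of strata. Near a general point, $\sigma$ is a submanifold of one stratum. The link of $\sigma$ in $V$ is therefore homotopy equivalent to an iterated suspension of the normal link of that stratum. This normal link is the link of a hypersurface in at least $c\ge4$ variables, and so it is simply connected ([**Mi**], Theorem 5.2).

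The link of $\sigma$ in $V$ is obtained from $L_\sigma$ by attaching the dual cones in $V$ of the simplices $\tau>\sigma$ of $\mathcal K$, in order of decreasing dimension. Each cone is attached along its entire base. That base is the link of $\tau$ in $V$, which is simply connected. The attachments thus change neither $\pi_0$ nor $\pi_1$, and $L_\sigma$ is simply connected. So is $M=F_+\cup_LF_-$.

c) By a), $H_j(W_\pm,M)\cong H_j(E,W_\mp)$ vanishes for $j\le c-1$. Also,
$$H_j(F_\mp,L)\cong H_j(M,F_\pm)\cong H_{j+1}(W_+,M).$$
Now use b) and the Hurewicz theorem.

d) By c) and the Blakers–Massey theorem, the map from $M$ to the homotopy fibre product of $W_+$ and $W_-$ over $E$ is $(2c-3)$-connected. By a), the map from that fibre product to $W_+\times W_-$ is $(2c-2)$-connected.

e) Apply $(\ddagger)$ to $E$ with $q=c$, and to $M$ with $q=c-1$. The blocks have dimension at least $2c-1$ and $2c-2$, respectively, so $3\le q\le n_\sigma-3$ in both cases. We obtain $\operatorname{hdim}\le c+2s-1\le2c-5$.

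f) The maps $\rho_\mp$ are induced by the inclusions $E-W_\mp\subseteq E-F_-$. All of the inclusions
$$F_+-L\ \subseteq\ W_\pm-F_-\ \subseteq\ E-F_-,\qquad E-W_\mp\ \subseteq\ W_\pm-F_-\ \subseteq\ W_\pm$$
are equivalences. Hence the identifications of $W_+$ with $W_-$ through $E-F_-$ and through $F_+$ agree. $\square$

**Theorem 3.2.** *Let $f$ and $g$ be germs on $(\mathbb C^N,\mathbf 0)$ with critical loci of dimension $s$, where $N\ge3s+4$. Let $k:(\Sigma f,\mathbf 0)\to(\Sigma g,\mathbf 0)$ be a subanalytic homeomorphism. The following are equivalent:*

a) *$k$ extends to a subanalytic equivalence between $f$ and $g$;*

b) *$k$ extends to an equivalence between $f$ and $g$;*

c) *the Seifert sheaves of $f$ and $g$ are isometric over $k$.*

*Proof.* Both germs are reduced, since $c\ge2$. Clearly a) implies b), and b) implies c) by 1.3. Assume c), and let $\alpha$ be an isometry. We use primes for the objects attached to $g$.

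**Step 1: the critical loci.** Glue two small closed balls along $k$, and triangulate the resulting compact subanalytic set. This gives triangulations for $f$ and $g$ in which $k$ is simplicial near $\mathbf 0$.

Identify the two ambient links of $\mathbf 0$ by an orientation-preserving PL homeomorphism. We then have two embeddings of the link of $\mathbf 0$ in $\Sigma f$ into $S^{2N-1}$. Since $2(2s-1)+2\le2N-1$, they are ambient isotopic ([**R-S**], Chapter 5). By coning, $k$ extends to an orientation-preserving PL homeomorphism of the ambient germs.

We may therefore assume that $\Sigma f=\Sigma g$ and that $k$ is the identity. Pass to a fine common subdivision. The two germs now give the same $E$, and Lemma 3.1 holds for both.

**Step 2: the half-spaces.** Apply Lemma 2.2 with $r=c-2$. The equivalence
$$\rho_+\alpha(\rho'_+)^{-1}:\Lambda W'_-\to\Lambda W_-$$
is $\Lambda\varphi$ for some $\varphi:W_-\to W'_-$. On each block, $\varphi$ is a homology isomorphism of simply connected spaces, so it is an equivalence. By 3.1.a, 3.1.e and $(\dagger)$, any two maps $W_-\to E$ are homotopic.

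We apply Proposition 2.5 to $Q=E$ and $A=W_-$, with $n=2N-1$ and $q=c$. The pair $(E,W_-)$ is $(c-1)$-connected, and $n-2q+2=2s+1\le c-1$. The other hypotheses were checked in 3.1. We obtain a homeomorphism $h$ of $E$ with $h(W_\pm)=W'_\pm$ and $h|_{W_-}\simeq\varphi$.

The cone of $h$ preserves orientation, since $h$ is concordant to the identity. Pull back all of the primed objects by this cone. We may then assume that
$$Z'_\pm=Z_\pm,\qquad\beta'=\beta,\qquad\rho_+\alpha=\rho'_+ .$$

**Step 3: the Milnor fibres.** We now have two splittings, $(F_+,F_-,L)$ and $(F'_+,F'_-,L')$, of the same $M$. As $\alpha$ is an isometry,
$$\beta\circ(\rho'_+\otimes\rho_-\alpha)=\beta\circ(\rho_+\alpha\otimes\rho_-\alpha)=\beta\circ(\rho'_+\otimes\rho'_-).$$
Since $\beta$ is perfect, $\rho_-\alpha=\rho'_-$. Thus $\rho_-\rho_+^{-1}=\rho'_-(\rho'_+)^{-1}$. By 3.1.f and 2.2, it follows that
$$\iota_-\iota_+^{-1}\simeq\iota'_-(\iota'_+)^{-1}.$$

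Put $\psi:=(\iota'_+)^{-1}\iota_+:F_+\to F'_+$. Then $\iota'_\pm\psi\simeq\iota_\pm$ for both signs. In other words, $\psi$ and the inclusion of $F_+$, regarded as maps into $M$, become homotopic in $W_+\times W_-$. By 3.1.d, 3.1.e and $(\dagger)$, they are homotopic in $M$.

We apply Proposition 2.5 to $Q=M$ and $A=F_+$, with $n=2N-2$ and $q=c-1$. The pair $(M,F_+)$ is $(c-2)$-connected, and
$$n-2q+2=2s+2\le c-2 .$$
The other hypotheses were again checked in 3.1. We obtain a concordance $H$ from the identity of $M$ to a homeomorphism which takes $F_\pm$ to $F'_\pm$.

Choose block-preserving collars of $M$ in $W_+$ and $W_-$; they are constructed by extending collars one block at a time. Use $H$ on each collar, with $M\times1$ placed along $M$, and use the identity elsewhere. This defines a homeomorphism of $E$ which preserves $W_\pm$ and takes $F_\pm$ to $F'_\pm$.

Its cone preserves the ambient orientation and the sets $Z_\pm$, and takes $Y_\pm$ to $Y'_\pm$. Hence it takes $V=Y_+\cap Y_-$ to $V'$, and it respects their normal orientations. Every homeomorphism that we used is PL in subanalytic triangulations, so the composite is a subanalytic equivalence which extends $k$. $\square$

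## §4. Applications to Stabilization and to Integral Vanishing Cycles

We first remove the restriction on the number of variables by adding squares.

**Corollary 4.1.** *Let $f$ and $g$ be arbitrary germs on $(\mathbb C^N,\mathbf 0)$, not necessarily reduced, with critical loci of dimension $s$. Let $m\ge0$ satisfy $N+m\ge3s+4$; for example, let $m=2s+3$. Then*
$$f+z_1^2+\dots+z_m^2\qquad\text{and}\qquad g+z_1^2+\dots+z_m^2$$
*are subanalytically equivalent if and only if the Seifert sheaves of $f$ and $g$ are isometric over a subanalytic homeomorphism. In particular, the answer is the same for all such $m$.*

*Proof.* Combine 1.4 and 3.2. The value $m=2s+3$ is allowed because $N\ge s+1$. $\square$

Next we measure what is lost in passing from $\mathbb S$ to $\mathbb Z$. Let $\pi_i$ be the $i$-th stable homotopy group of spheres, which is finite for $i\ge1$. All Ext groups below are taken in the derived category of the germ $(\Sigma,\mathbf 0)$.

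**Theorem 4.2.** *Suppose that $N\ge3s+4$, and put $\mathbf P=\mathbf P_f$. Consider the germs $g$ on $(\mathbb C^N,\mathbf 0)$ whose integral Seifert sheaves are isometric to that of $f$ over a subanalytic homeomorphism. The number of subanalytic equivalence classes of such germs is at most*
$$\prod_{i\ge1}\big|\operatorname{Ext}^i(\mathbf P,\mathbf P\overset L\otimes\pi_i)\big|\cdot\big|\operatorname{Ext}^{i+1}(\mathbf P,\mathbf P\overset L\otimes\pi_i)\big| ,$$
*and this number is finite.*

*Proof.* Fix a triangulation for $f$, and let $\mathcal K$ be as in Section 3. Transport the Seifert sheaf of each $g$ to $\Sigma f$. Its integral homology is constructible for the fixed triangulation. Since homology detects equivalences, the sheaf itself is constructible for that triangulation. By 3.2, it suffices to count the isometry classes of diagrams $(\Phi,\theta)$ on $\mathcal K$ which reduce to the integral Seifert sheaf of $f$.

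The Ext groups may be computed on the finite set $\mathcal K$. Hence they are finite, and they vanish for large $i$.

Let $R_i$ be the $i$-th Postnikov truncation of $\mathbb S$, so that $R_0=\mathbb Z$. The map $R_i\to R_{i-1}$ is a square-zero extension by $\pi_i[i]$ ([**L1**], 7.4.1). We use the standard deformation theory of modules along such an extension, which follows from the patching theorem in [**L2**], 16.2.

Suppose that $(\Phi,\theta)$ is given over $R_{i-1}$. If $\Phi$ lifts to $R_i$, then its lifts, up to equivalence, form a torsor under
$$[\mathbf P,\mathbf P\otimes\pi_i[i+1]]=\operatorname{Ext}^{i+1}(\mathbf P,\mathbf P\otimes\pi_i).$$
Fix one of these lifts. The homotopy classes of lifts of $\theta$, if there are any, form a torsor under
$$[\mathbf P\otimes\mathbf P,\ \omega_\Sigma\otimes\pi_i[i]]\cong\operatorname{Ext}^i(\mathbf P,\mathbf P\otimes\pi_i),$$
where the isomorphism comes from 1.2.a. Thus the displayed product bounds the number of isometry classes over every $R_i$.

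Finally, the dimensions of the cells of all our diagrams are bounded in terms of $\mathbf P$ and $\mathcal K$. For one sufficiently large $i$, the maps
$$[\Phi,\Phi']\to[\Phi,\Phi'\otimes R_i],\qquad[\Phi\otimes\Phi,\omega_\Sigma[-2N]]\to[\Phi\otimes\Phi,\omega_\Sigma[-2N]\otimes R_i]$$
are therefore bijective for all of them. An isometry over $R_i$ then lifts to a map over $\mathbb S$ which respects the pairings. This map is an equivalence, because it is one on homology. $\square$

When $s=0$, the sheaf $\mathbf P$ is a free abelian group and the product equals $1$. This is the classification of Durfee and Kato.

We can also dispense with the pairing. We use the following theorem of Bayer-Fluckiger, Kearton and Wilson [**BKW**]: if a ring with involution is finitely generated as an abelian group, then its self-adjoint units form finitely many classes under $u\sim a^*ua$, where $a$ runs over the units.

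**Theorem 4.3.** *Suppose that $N\ge3s+4$. Consider the germs $g$ on $(\mathbb C^N,\mathbf 0)$ for which there are a subanalytic homeomorphism $k:(\Sigma f,\mathbf 0)\to(\Sigma g,\mathbf 0)$ and an isomorphism $k^*\mathbf P_g\cong\mathbf P_f$ commuting with the monodromies. These germs fall into finitely many subanalytic equivalence classes. In particular, they have only finitely many embedded topological types.*

*Proof.* By 1.2 and 4.2, it suffices to show that $\mathbf P_f[-N]$ carries only finitely many isometry classes of perfect pairings $\theta$ such that
$$\theta(x,y)=\theta(T^{-1}y,x).$$
We use elements as shorthand for identities between morphisms, with the sign rule understood. Applying the relation twice shows that each such pairing is $T$-invariant.

Fix one such pairing, $\theta_0$. Let $\mathcal A$ be the ring of endomorphisms of the germ $\mathbf P_f$ which commute with $T$. By constructibility, $\mathcal A$ is a finitely generated abelian group.

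Define $a^*$ by $\theta_0(a^*x,y)=\theta_0(x,ay)$. Since $T^*=T^{-1}$, this operation preserves $\mathcal A$. It is an involution there, because
$$\theta_0(x,a^*y)=\theta_0(a^*T^{-1}y,x)=\theta_0(T^{-1}y,ax)=\theta_0(ax,y).$$

Any other pairing of the above kind has the form $\theta(x,y)=\theta_0(ux,y)$, for an automorphism $u$. Invariance under $T$ shows that $u\in\mathcal A$. Moreover,
$$\theta_0(ux,y)=\theta_0(uT^{-1}y,x)=\theta_0(x,uy),$$
so $u^*=u$. The pairings given by $u$ and $a^*ua$ are isometric by means of $a$. The theorem quoted above completes the proof. $\square$

For one-dimensional critical loci, we obtain a classification under arbitrary homeomorphisms.

**Corollary 4.4.** *Suppose that $s=1$ and $N\ge7$. Then $f$ and $g$ are equivalent if and only if their Seifert sheaves are isometric over some homeomorphism of the critical loci. In that case, they are subanalytically equivalent.*

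*If $\Sigma f$ is irreducible, then the integral Seifert sheaf of $f$ is shared by at most $2^e$ equivalence classes, where*
$$e=\dim_{\mathbb F_2}\operatorname{Ext}^1_{\mathbb F_2}\big(\mathbf P_f\overset L\otimes\mathbb F_2,\ \mathbf P_f\overset L\otimes\mathbb F_2\big).$$

*Proof.* Each critical locus is a union of disks which meet at the origin. A germ of a homeomorphism between two such unions is isotopic, fixing the origin, to a subanalytic one. The Seifert sheaves are locally constant away from the origin, so the isotopy identifies their pull-backs. The first assertions now follow from 1.3 and 3.2.

Suppose that $\Sigma f$ is irreducible. For each prime $p$, the complex $\mathbf P_f\otimes^L\mathbb F_p$ is the perverse sheaf of vanishing cycles over $\mathbb F_p$. It lives on a disk and is locally constant off the origin.

Between perverse sheaves of this kind, $\operatorname{Ext}^i$ vanishes for $i\ge2$. Indeed, a simple one is a point sheaf, a shifted constant sheaf, or a shifted extension by zero of a local system. The Ext groups from these three are computed by a costalk, a stalk, and the cohomology of a circle, and in each case they vanish above degree one.

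The only remaining factor in 4.2 is the first Ext group for $\pi_1=\mathbb Z/2$, and it has order $2^e$. $\square$

*Remark 4.5.* Some restriction on $N$ is necessary: the Seifert form does not determine the topological type of a plane curve [**DB-M**].

Two questions remain open. For $s\ge2$, we have proved that an isometry produces an equivalence only when the homeomorphism of critical loci is subanalytic, although 1.3 holds for every homeomorphism. Also, we do not know whether two inequivalent holomorphic germs with $N\ge3s+4$ can have isometric integral Seifert sheaves.
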